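# Sharp stability of the Li–Yau inequality for spheres in every multiplicity and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A branched sphere in $\mathbb R^n$ with a point of multiplicity $k$ has Willmore energy $4\pi k+\delta$ with $\delta\ge0$. We show that if $\delta<4\pi$, the differential of its inversion at that point differs from that of a minimal surface by a rotation field and a conformal factor, both of size comparable to $\sqrt\delta$. The rate and the threshold are optimal, and the constant is independent of $n$ and polynomial in $k$. This gives the optimal rate in the Lamm–Nguyen rigidity theorems for the catenoid, Enneper's surface and Chen's graph. It also gives the De Lellis–Müller estimate on the full range $W<8\pi$ in every codimension, with a constant independent of $n$.

## 1. Introduction

Throughout, $n\ge3$, $S^2=\mathbb C\cup\{\infty\}$, $\mathcal I(x)=x/|x|^2$ and $W(f)=\frac14\int|H|^2d\mu$. Matrices carry the inner product $\langle U,U'\rangle=\frac12\operatorname{tr}(U^TU')$.

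A *branched sphere* is a map $f\in W^{2,2}(S^2,\mathbb R^n)$ with $\int|A|^2d\mu<\infty$ which, outside a finite set, is conformal with $\log|\nabla f|$ locally bounded. By [KL, Theorem 3.1 and its proof], which builds on [MŠ], each $p\in S^2$ has a branch order $m=m(p)\ge0$. In a coordinate centred at $p$,
$$\log|\nabla f|-m\log|z|\ \text{ is continuous},\qquad |f(z)-f(p)|\asymp|z|^{m+1}.\tag{1.1}$$

The *multiplicity* of $x_0\in f(S^2)$ is $k=\sum_{f(p)=x_0}(m(p)+1)$. Put $Y=\mathcal I(f-x_0)$. The inversion and Gauss–Bonnet formulas ([N]; see [LN, Theorem 2.3]) give
$$\delta:=W(f)-4\pi k=W(Y),\qquad \int|A_Y|^2d\mu_Y=4\delta+8\pi(k-1)-4\pi\sum_{p\in S^2}m(p).\tag{1.2}$$
Thus $\delta\ge0$ is the deficit in the Li–Yau inequality [LY].

### Previous results

Lamm and Nguyen [LN] proved that, as $\delta\to0$, a suitably normalised $f$ approaches a model surface in $W^{2,2}$. Their spherical models are the round sphere, the inverted catenoid, the inverted Enneper surface and the inverted Chen graph. They argue by contradiction and obtain no rate.

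For the round sphere, the rate $\sqrt\delta$ is due to De Lellis and Müller [DM] when $n=3$, and to Lamm and Schätzle [LS1] in general. The constant in [LS1] depends on $n$. The energy there must lie below $8\pi$ for $n=3$, below $20\pi/3$ for $n=4$, and below $6\pi$ for $n\ge5$. Bi and Zhou extended the estimate to varifolds with small deficit [BZ1] and proved an analogue for the Clifford torus [BZ2].

For the other three models, Lamm and Schätzle [LS2] added qualitative closeness of the conformal factors and noted that the linear estimate was unknown. They also showed that $W^{2,2}$-rigidity fails at higher energy levels, and already for double points in $\mathbb R^4$, because bubbles can split off. I know of no earlier rate for these three models, and of no stability estimate for general $k$.

### New results

The main theorem is uniform under bubbling.

**Theorem A.** *Let $f$ be a branched sphere in $\mathbb R^n$, let $x_0$ have multiplicity $k\ge1$, and suppose $\delta=W(f)-4\pi k<4\pi$. Put $Y=\mathcal I(f-x_0)$. Then there are $R\in W^{1,2}(S^2,SO(n))$, $\lambda\in W^{1,2}\cap L^\infty(S^2)$ and a meromorphic $\mathbb C^n$-valued $1$-form $\Phi$ with $\Phi\cdot\Phi=0$ such that*
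$$\partial Y=e^{\lambda}R\,\Phi\tag{1.3}$$
*and, with an absolute constant $C$,*
$$\|\nabla R\|_{L^2}+\|\nabla\lambda\|_{L^2}+\|\lambda\|_{L^\infty}\le \frac{C\,k^{15}}{(4\pi-\delta)^{24}}\,\sqrt\delta .\tag{1.4}$$
*The form $\Phi$ has a pole of order $m(p)+2$ at each $p\in f^{-1}(x_0)$ and vanishes to order exactly $m(p)$ at every other $p$. Conversely, every representation (1.3) satisfies $\|\nabla R\|_{L^2}\ge\sqrt{2\delta}$.*

Equivalently, $dY=e^\lambda R\,dX$, where $X=2\operatorname{Re}\int\Phi$ is a complete minimal surface with the same ends and branch points as $Y$. If $x_0$ has one preimage, then $X$ is single-valued. With several preimages $X$ may have translational periods, and Section 7 shows that these cannot be avoided in general.

In all cases the two induced metrics differ by the factor $e^{2\lambda}$. Differentiating $dY=e^\lambda R\,dX$ and taking normal parts gives
$$|A_Y-e^\lambda RA_X|_Y^2\,d\mu_Y\le2|\nabla R|^2\,dx\,dy .\tag{1.5}$$

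The next two theorems sharpen the four theorems of [LN] on spheres. The first also improves [LS1].

**Theorem B.** *Let $f$ be an unbranched sphere in $\mathbb R^n$ with area $4\pi$ and $W(f)=4\pi+\delta\le8\pi-\eta$, where $\eta>0$. There are a conformal automorphism $\varphi$ of $S^2\subset\mathbb R^3$ and an affine isometric embedding $\iota:\mathbb R^3\to\mathbb R^n$ such that, with $e^{2u}g_{S^2}$ the metric induced by $f\circ\varphi$,*
$$\|f\circ\varphi-\iota\|_{W^{2,2}(S^2)}+\|u\|_{L^\infty}\le C(\eta)\sqrt\delta .$$
*The constant does not depend on $n$.*

Write $[\![R,\lambda]\!]=\|R-I\|_{W^{1,2}(S^2)}+\|\nabla\lambda\|_{L^2}+\|\lambda\|_{L^\infty}$.

**Theorem C.** *There are absolute constants $\delta_0,C>0$ with the following property. Let $\delta\le\delta_0$, and let $f$ be a branched sphere satisfying one of these conditions:*

1. *$n=3$, $f$ is unbranched and has a double point, and $\int|A|^2d\mu=24\pi+4\delta$;*
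2. *$n=3$, $f$ has exactly one branch point, of order $2$, and $\int|A|^2d\mu=32\pi+4\delta$;*
3. *$n\ge4$, $f$ has exactly one branch point, of order $1$, and $\int|A|^2d\mu=20\pi+4\delta$.*

*Let $f_0$ be, respectively, the inverted catenoid, Enneper surface or Chen graph fixed in Section 6. Then there are a Möbius transformation $\sigma$ and a conformal automorphism $\varphi$ such that $g=\sigma\circ f\circ\varphi$ satisfies $dg=e^\lambda R\,df_0$, where $R$ is $SO(n)$-valued and*
$$\|g-f_0\|_{W^{2,2}(S^2)}+[\![R,\lambda]\!]\le C\sqrt\delta .$$

As in [LS2, §3.1], we use the ordinary $W^{2,2}$ norm. In the unbranched cases it is equivalent to the weighted norm of [LN]. In the branched cases the weighted distance can be infinite for arbitrarily small $\delta$ (Section 7), and the bound on $[\![R,\lambda]\!]$ takes its place.

The method also applies to maps $v:S^2\to S^2$, with defect $\delta_v=\frac12\int|\nabla v|^2-4\pi|\deg v|$. Linear $W^{1,2}$-stability holds in degree $\pm1$ [BMS]. In higher degree, Rupflin [R] showed that the $W^{1,2}$ distance requires several rational maps and carries a logarithmic loss. Both effects disappear when distance is measured by a rotation field.

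**Corollary D.** *If $v\in W^{1,2}(S^2,S^2)$ has degree $d$ and $\delta_v<8\pi$, then $v=Rv_0$. Here $v_0$ is rational in $z$ or $\bar z$ of degree $d$, and $R\in W^{1,2}(S^2,SO(3))$ satisfies*
$$\int|\nabla R|^2\le C(1+|d|)^{15}(8\pi-\delta_v)^{-24}\,\delta_v .$$

### Method and conventions

We look for a gauge transformation that makes $\partial Y$ holomorphic, in the spirit of Hélein's moving frames [H]. An element of the cokernel of the linearised problem turns out to be the differential of a conformal sphere in $\mathbb R\oplus\mathfrak{so}(n)$ with Willmore energy at most $\delta$. No such sphere exists when $\delta<4\pi$. For $n=3$ this is the mechanism behind the simplest quaternionic Plücker estimate [FLPP]. We make it quantitative in scale-invariant norms. We then solve the nonlinear problem by penalisation, as in Ekeland's principle [E].

Unless stated otherwise, $c,C$ are positive absolute constants. The space $\dot H^1$ consists of maps on $\mathbb C$ with gradient in $L^2$. Modulo constants it is a Hilbert space that coincides with $W^{1,2}(S^2)$, and $C_c^\infty$ is dense in it.

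The Poincaré, Sobolev and Morrey inequalities used below follow from the pointwise Riesz potential estimate. They therefore hold with the same constants for maps into any finite-dimensional normed space.

We also use Wente's inequality [W, BC]: if $\lambda,p_j,q_j\in\dot H^1$ and $-\Delta\lambda=\sum_j(\partial_xp_j\,\partial_yq_j-\partial_yp_j\,\partial_xq_j)$, then
$$\operatorname{osc}\lambda\le C\sum_j\|\nabla p_j\|_2\|\nabla q_j\|_2\le C\|\nabla p\|_2\|\nabla q\|_2 .$$

## 2. Algebra of the Gauss map

Let $\mathfrak g=\mathfrak{so}(n)$ and $(v\wedge v')x=\langle v,x\rangle v'-\langle v',x\rangle v$. The Grassmannian of oriented planes is
$$Q=\{e_1\wedge e_2: e_1,e_2\text{ orthonormal}\}\subset\mathfrak g .$$
Its tangent space at $\nu=e_1\wedge e_2$ is
$$\mathfrak p_\nu=\{e_1\wedge v+e_2\wedge v':\ v,v'\perp e_1,e_2\}.$$
We have $[\nu,e_1\wedge v+e_2\wedge v']=e_2\wedge v-e_1\wedge v'$. The orthogonal complement of $\mathfrak p_\nu$ consists of the block diagonal matrices. It commutes with $\nu$ and contains $[\mathfrak p_\nu,\mathfrak p_\nu]$.

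Let $E=\mathbb R\oplus\mathfrak g$. For $U\in\mathfrak g$ define a skew-symmetric endomorphism of $E$ by
$$J_U(t,U')=\big(-\langle U,U'\rangle,\ tU+[U,U']\big),$$
and let $|U|_*$ be its operator norm. This is a conjugation-invariant norm on $\mathfrak g$. It equals $\max(|U|,\|\operatorname{ad}U\|)$, so
$$|U|\le|U|_*\le2|U| .$$

For $\nu\in Q$, the map $J=J_\nu$ is an orthogonal complex structure on
$$E_\nu=\mathbb R\oplus\mathbb R\nu\oplus\mathfrak p_\nu$$
and vanishes on $E_\nu^\perp$. In particular, $|U|_*=|U|$ whenever $U$ is a multiple of an element of $Q$.

**Lemma 2.1.** *Let $\nu=e_1\wedge e_2$ and $J=J_\nu$.*

(a) *If $U\in\mathfrak p_\nu$ and $w\in E_\nu$, then $J_{JU}Jw=J_Uw$. Moreover $J_UJw$ is orthogonal to both $w$ and $Jw$.*

(b) *For $\phi\in\mathbb C(e_1-ie_2)$ put $(t,U)\bullet\phi=U\phi-t\phi$. Then $(Jw)\bullet\phi=-i\,(w\bullet\phi)$ for all $w\in E$.*

*Proof.* (a) For $w=(1,0)$ both sides equal $U$, and for $w=(0,\nu)$ both equal $-JU$. For $w\in\mathfrak p_\nu$ use $\langle JU,Jw\rangle=\langle U,w\rangle$ and
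$$0=[\nu,[U,Jw]]=[JU,Jw]-[U,w].$$
Replacing $U$ by $JU$ gives $J_UJw=-J_{JU}w$. Skew-symmetry now gives both orthogonality relations.

(b) We have $\nu\phi=i\phi$, which settles $w=(1,0)$ and $w=(0,\nu)$. For $w\in\mathfrak p_\nu$ we have $\nu w\phi=0$, so $[\nu,w]\phi=-iw\phi$. On $E_\nu^\perp$ both sides vanish. ∎

For $\nu\in\dot H^1(\mathbb C,Q)$ define
$$a(\nu)=\tfrac12(\nu_x-[\nu,\nu_y])\in\mathfrak p_\nu,\qquad \mathcal E(\nu)=\int|a(\nu)|_*^2,\qquad \omega(\nu)=\langle\nu_x,[\nu,\nu_y]\rangle .$$
Then
$$|\nabla\nu|^2=4|a(\nu)|^2+2\omega(\nu).\tag{2.1}$$

Suppose $\nu=e_1\wedge e_2$ is the Gauss map of a conformal immersion $Y$, so that $Y_x=e^ue_1$ and $Y_y=e^ue_2$. With $A_{ij}=(\partial_i\partial_jY)^\perp$ we have $\partial_j\nu=e^{-u}(A_{1j}\wedge e_2+e_1\wedge A_{2j})$. Hence
$$a(\nu)=\tfrac12e^uH\wedge e_2,\qquad \mathcal E(\nu)=\|a(\nu)\|_2^2=W(Y),\qquad\|\nabla\nu\|_2^2=\int|A|^2d\mu .\tag{2.2}$$

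For $S\in\dot H^1(\mathbb C,SO(n))$ put $\nu^S=\operatorname{Ad}_S\nu=S\nu S^{-1}$ and $\theta_j=S^{-1}\partial_jS$. From $\partial_j\nu^S=\operatorname{Ad}_S(\partial_j\nu-[\nu,\theta_j])$ we obtain
$$\operatorname{Ad}_S^{-1}a(\nu^S)=a(\nu)-\tfrac12\big([\nu,\theta_1]-[\nu,[\nu,\theta_2]]\big)\tag{2.3}$$
and
$$\begin{aligned}\omega(\nu^S)-\omega(\nu)&=\langle\nu_x,\theta_2\rangle-\langle\nu_y,\theta_1\rangle-\langle\nu,[\theta_1,\theta_2]\rangle\\&=\langle(S\nu)_x,S_y\rangle-\langle(S\nu)_y,S_x\rangle .\end{aligned}$$
Jacobians of $\dot H^1$ functions have integral zero, so
$$\int\omega(\nu^S)=\int\omega(\nu).\tag{2.4}$$

## 3. Two analytic lemmas

The first lemma is a dimension-free form of the Jacobian estimate of [CLMS]. We prove it by extension to the half-space, as in [BN]. Put
$$[F]=\sup_{z,r}\ \frac1r\int_{B_r(z)}|\nabla F| .$$

**Lemma 3.1.** *For $\nu\in\dot H^1(\mathbb C,Q)$ and $F\in\dot H^1(\mathbb C,E)$,*
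$$\Big|\int\langle J_\nu F_x,F_y\rangle\Big|\le C\,[F]\,\|\nabla\nu\|_2\|\nabla F\|_2 .$$

*Proof.* Fix a mollifier $\chi$ supported in $B_1$. Set $\tilde F(z,t)=\int\chi(\zeta)F(z+t\zeta)\,d\zeta$ for $t>0$, and define $\tilde\nu$ in the same way. Let $M_F,M_\nu\in L^2$ be the Hardy–Littlewood maximal functions of $|\nabla F|$ and $|\nabla\nu|$. The full gradients in $(z,t)$ satisfy
$$|\nabla\tilde\nu|\le CM_\nu,\qquad|\nabla\tilde F|\le C\min(M_F,[F]/t).$$

The $2$-form $\Omega(v,v')=\langle J_{\tilde\nu}\partial_v\tilde F,\partial_{v'}\tilde F\rangle$ satisfies $|\Omega|\le CM_F^2$ and $|d\Omega|\le C|\nabla\tilde\nu||\nabla\tilde F|^2$. The first bound justifies Stokes' theorem on slabs $\mathbb C\times[t_1,t_2]$.

As $t\to0$, the integral of $\Omega$ over $\mathbb C\times\{t\}$ tends to the integral in the statement. As $t\to\infty$ it tends to $0$, because $\|\nabla_z\tilde F(\cdot,t)\|_2\to0$. So the integral in the statement is bounded by
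$$C\int_{\mathbb C}M_\nu\int_0^\infty\min(M_F,[F]/t)^2\,dt=2C[F]\int_{\mathbb C}M_\nu M_F .$$
The maximal theorem finishes the proof. ∎

The second lemma is a robust form of Willmore's inequality $W\ge4\pi$.

**Lemma 3.2.** *Let $s,\eta\in(0,1]$. Let $\beta=(\beta_1,\beta_2)\in L^2(\mathbb C,E)^2$ satisfy $\beta_1\perp\beta_2$ and $|\beta_1|=|\beta_2|$ almost everywhere, with $\|\beta_1\|_2=1$. Let $F\in\dot H^1(\mathbb C,E)$ satisfy $[F]>s$ and $\Delta F=h+h'$, where $h'\in L^1$ and*
$$h\perp\beta_1,\beta_2,\qquad|h|\le2V|\beta_1|,\qquad\int V^2\le4\pi-\eta .$$
*Then $\varepsilon:=\|\nabla F-\beta\|_2+\|h'\|_1\ge c\,s^{14}\eta^{12}$.*

*Proof.* The statement is invariant under translation and scaling of $\mathbb C$, so assume $\int_{B_1}|\nabla F|\ge s$. Put
$$\kappa=c_0\eta^{5/2},\qquad r=\kappa^2s^6,$$
where $c_0$ is a small absolute constant chosen below. We may assume $\varepsilon\le\kappa sr$, since otherwise the conclusion holds.

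*Step 1: an upper bound for the conformal area.* We claim that for all $y\in E$ and $\rho>0$,
$$\int p^2\le4\pi-\eta+C\varepsilon(\rho^{-1}+\rho^{-2}),\qquad p:=\frac{2\rho|\beta_1|}{\rho^2+|F-y|^2}.\tag{3.1}$$
This is the conformal area inequality of [LY] with an error term.

Let $Z(x)=x/q$, where $q=\rho^2+|x|^2$. Then $|Z|\le\rho^{-1}$ and $\|DZ\|\le\rho^{-2}$. Since $\Delta F\in L^1$, we may test the equation with $Z(F-y)\in\dot H^1\cap L^\infty$, using mollification and logarithmic cutoffs. Replacing $\nabla F$ by $\beta$ in the result gives
$$\int\sum_j\langle\beta_j,DZ\,\beta_j\rangle\le\int|\langle h,Z\rangle|+C\varepsilon(\rho^{-1}+\rho^{-2}).$$
Write $x=F-y$, and let $x^\perp$ be its component orthogonal to $\beta_1,\beta_2$. Then
$$\sum_j\langle\beta_j,DZ\,\beta_j\rangle=\frac{2|\beta_1|^2(\rho^2+|x^\perp|^2)}{q^2},\qquad|\langle h,Z\rangle|\le\frac{V^2}2+\frac{2|\beta_1|^2|x^\perp|^2}{q^2}.$$
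This proves (3.1).

*Step 2: a disc on which $F$ is almost affine.* For small $c_0$ we have $\int_{B_1}|\beta_1|\ge s/2$. By Cauchy–Schwarz, the set $\{z\in B_1:|\beta_1|\ge s/4\pi\}$ has measure at least $s^2/16$.

We have $\|\Delta F\|_1\le C$, so the function
$$P(z)=\int|\Delta F(\zeta)|\,|\zeta-z|^{-3/2}d\zeta$$
satisfies $\int_{B_1}P\le C$. Also $\nabla F=G*\Delta F$ almost everywhere, where $G(z)=z/(2\pi|z|^2)$. Indeed, the difference is harmonic and lies in $L^1+L^2+L^3$.

By Chebyshev's inequality there is $z_0\in B_1$ at which this representation holds, $T:=\beta(z_0)$ is a conformal linear map $\mathbb R^2\to E$, and
$$\alpha:=|\beta_1(z_0)|\ge\frac s{4\pi},\qquad|\nabla F(z_0)-T|\le\frac{8\varepsilon}s,\qquad P(z_0)\le\frac C{s^2}.$$

Let $B=B_r(z_0)$. Treating $|\zeta-z_0|\le2r$ and $|\zeta-z_0|>2r$ separately, we find
$$\frac1{|B|}\int_B|G(z-\zeta)-G(z_0-\zeta)|\,dz\le C\min\Big(\frac1{|\zeta-z_0|},\frac r{|\zeta-z_0|^2}\Big)\le\frac{Cr^{1/2}}{|\zeta-z_0|^{3/2}}.$$
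Consequently
$$\frac1{|B|}\int_B\big(|\nabla F-T|+|\beta-T|\big)\le C\Big(\frac{r^{1/2}}{s^2}+\frac\varepsilon s+\frac\varepsilon r\Big)\le C\kappa\alpha .$$
Let $y$ be the mean of $F$ on $B$. Poincaré's inequality gives
$$\frac1{|B|}\int_B|F-y-T(z-z_0)|\le C\kappa\alpha r .$$

*Step 3: a lower bound for the conformal area.* Let $N=(16\pi/\eta)^{1/2}$ and $\rho=\alpha r/N$, and put
$$p_0=\frac{2\rho\alpha}{\rho^2+\alpha^2|z-z_0|^2}.$$
Then $\int_Bp_0^2=4\pi N^2/(1+N^2)\ge4\pi-\eta/4$. Moreover $p_0\le2\alpha/\rho$ and
$$|p-p_0|\le\frac2\rho|\beta-T|+\frac{2\alpha}{\rho^2}|F-y-T(z-z_0)| .$$
Step 2 therefore gives $\int_B2p_0|p-p_0|\le C\kappa N^3$. Choose $c_0$ so that this is at most $\eta/4$. Since $p^2\ge p_0^2-2p_0|p-p_0|$, we get $\int p^2\ge4\pi-\eta/2$.

Finally $\rho\ge\rho_0:=sr/(4\pi N)=c\,s^7\eta^{11/2}$, and $\rho_0\le1$. So (3.1) yields $\varepsilon\ge c\,\eta\rho_0^2$, which is the claim. ∎

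## 4. The linear estimate

Let $\nu\in\dot H^1(\mathbb C,Q)$ and $J=J_\nu$. Let $L^2(E_\nu)$ be the space of $w\in L^2(\mathbb C,E)$ with $w(z)\in E_{\nu(z)}$ almost everywhere. Define
$$L_\nu:\dot H^1(\mathbb C,E)\to L^2(E_\nu),\qquad L_\nu\xi=\tfrac12(J\xi_x-J^2\xi_y).$$

**Proposition 4.1.** *Let $\Lambda\ge1$ and $\eta\in(0,1]$. If $\|\nabla\nu\|_2\le\Lambda$ and $\mathcal E(\nu)\le4\pi-\eta$, then $L_\nu$ has a right inverse of norm at most $C\Lambda^{15}\eta^{-12}$.*

*Proof.* Let $w\in L^2(E_\nu)$ with $\|w\|_2=1$. Put $\beta=(w,Jw)$ and
$$\ell(\xi):=2\int\langle w,L_\nu\xi\rangle=\int\langle\beta_1,\xi_y\rangle-\langle\beta_2,\xi_x\rangle .$$
By Hilbert space duality it suffices to show that the norm $\tau$ of $\ell$ on $\dot H^1$ is at least $c\Lambda^{-15}\eta^{12}$. We may assume that $\tau$ is smaller than a small absolute constant.

Let $b$ be the divergence-free part of $\beta$ in the Helmholtz decomposition. Then $\|b\|_2=\tau$, and $\beta$ may be replaced by $b$ in the formula for $\ell$.

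For $\zeta\in C_c^\infty(\mathbb C,E)$ we compute $\ell(J\zeta)$ in both ways. Using $\beta$ and skew-symmetry,
$$\ell(J\zeta)=-\int\langle\beta,\nabla\zeta\rangle-\int\langle h,\zeta\rangle,\qquad h:=J_{\nu_y}w-J_{\nu_x}Jw .$$
By Lemma 2.1(a),
$$h=(J_{J\nu_y}-J_{\nu_x})Jw=-2J_{a(\nu)}Jw .$$
Hence $h\perp\beta_1,\beta_2$ and $|h|\le2|a(\nu)|_*|\beta_1|$. This is the essential cancellation: only the part $a(\nu)$ of $\nabla\nu$ appears in $h$.

Using $b$ instead,
$$\ell(J\zeta)=\int\langle b',\nabla\zeta\rangle+\int\langle h',\zeta\rangle,\qquad b'=(Jb_2,-Jb_1),\quad h'=J_{\nu_x}b_2-J_{\nu_y}b_1 .$$
Here $\|b'\|_2\le\tau$ and $\|h'\|_1\le2\Lambda\tau$. Comparing the two formulas gives $\operatorname{div}(\beta+b')=h+h'$.

Let $\nabla F$ be the gradient part of $\beta+b'$. Then
$$\Delta F=h+h',\qquad\|\nabla F-\beta\|_2\le2\tau .$$
Since $\int\langle J\beta_1,\beta_2\rangle=1$ and $\tau$ is small, we have $\int\langle JF_x,F_y\rangle\ge\frac12$ and $\|\nabla F\|_2\le2$. Lemma 3.1 gives $[F]>c/\Lambda$. Lemma 3.2, with $V=|a(\nu)|_*$, now gives $4\Lambda\tau\ge c\Lambda^{-14}\eta^{12}$. ∎

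## 5. The gauge, and proofs of Theorem A and Corollary D

Fix $\nu$ as in Proposition 4.1, and let $J=J_\nu$. For $S\in\dot H^1(\mathbb C,SO(n))$ and real $\lambda\in\dot H^1$, put $\Theta_j=(\partial_j\lambda,S^{-1}\partial_jS)\in E$ and
$$D(S,\lambda)=a(\nu)-\tfrac12(J\Theta_1-J^2\Theta_2)\in L^2(E_\nu).$$
By (2.3), the $\mathfrak p_\nu$-component of $D(S,\lambda)$ is $\operatorname{Ad}_S^{-1}a(\nu^S)$. We let $\operatorname{Ad}_S$ act trivially on the summand $\mathbb R$ of $E$.

**Proposition 5.1.** *There is a pair $(S,\lambda)$ with $D(S,\lambda)=0$ and*
$$\|\nabla S\|_2+\|\nabla\lambda\|_2\le C\Lambda^{15}\eta^{-12}\mathcal E(\nu)^{1/2},\qquad\|\lambda\|_\infty\le C\Lambda^{30}\eta^{-24}\mathcal E(\nu)^{1/2}.$$

*Proof.* Split $w\in L^2(E_\nu)$ as $w'+w''$, with $w'\in\mathfrak p_\nu$ and $w''\in\mathbb R\oplus\mathbb R\nu$. Set
$$\|w\|_\nu^2=\int|w'|_*^2+|w''|^2 .$$
This is a norm with $\|w\|_2\le\|w\|_\nu\le2\|w\|_2$. Let $\Gamma\ge\Lambda$ be the bound of Proposition 4.1 for the parameters $(8\Lambda,\eta)$. We minimise
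$$\mathcal F(S,\lambda)=\|D(S,\lambda)\|_\nu+\frac1{4\Gamma}\|\Theta\|_2 .$$

Along a subsequence of a minimising sequence, $S$ converges almost everywhere, while $\nabla S$ and $\nabla\lambda$ converge weakly in $L^2$. Thus $\Theta$ and $D$ converge weakly to the corresponding quantities of the limit. So a minimiser $(S,\lambda)$ exists, and
$$\mathcal F(S,\lambda)\le\mathcal F(I,0)=\mathcal E(\nu)^{1/2}.\tag{5.1}$$
In particular $\mathcal E(\nu^S)\le\mathcal E(\nu)\le4\pi-\eta$. By (2.1) and (2.4),
$$\|\nabla\nu^S\|_2^2\le\Lambda^2+16\pi\le(8\Lambda)^2 .$$
Hence Proposition 4.1 applies to $\nu^S$.

Suppose $D=D(S,\lambda)\neq0$. By that proposition and density, there is $\xi=(\xi_0,\xi_1)\in C_c^\infty(\mathbb C,\mathbb R\oplus\mathfrak g)$ with
$$\|\operatorname{Ad}_S^{-1}L_{\nu^S}\xi-D\|_2\le\tfrac14\|D\|_2,\qquad\|\nabla\xi\|_2\le\Gamma\|D\|_2 .$$
For the competitor $(e^{t\xi_1}S,\lambda+t\xi_0)$ we have, in $L^2$,
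$$\Theta^t=\Theta+t\operatorname{Ad}_S^{-1}\nabla\xi+O(t^2),\qquad D^t=D-t\operatorname{Ad}_S^{-1}L_{\nu^S}\xi+O(t^2).$$
For small $t>0$, up to errors $O(t^2)$, the first term of $\mathcal F$ drops by at least $\frac t2\|D\|_\nu$. The second rises by at most $\frac t4\|D\|_\nu$. This contradicts minimality. So $D=0$, and (5.1) gives the first estimate.

The components of $D=0$ in $\mathbb R\oplus\mathbb R\nu$ read $\lambda_y=\langle S\nu,S_x\rangle$ and $\lambda_x=-\langle S\nu,S_y\rangle$. Therefore
$$-\Delta\lambda=\langle(S\nu)_x,S_y\rangle-\langle(S\nu)_y,S_x\rangle .$$
Wente's inequality gives
$$\operatorname{osc}\lambda\le C(\Lambda+\|\nabla S\|_2)\|\nabla S\|_2\le C\Gamma^2\mathcal E(\nu)^{1/2}.$$
Subtracting a constant from $\lambda$ finishes the proof. ∎

**Proof of Theorem A.** Let $\nu$ be the Gauss map of $Y$. Points are removable for bounded maps of finite energy. So (1.2) and (2.2) give $\nu\in\dot H^1(\mathbb C,Q)$, $\mathcal E(\nu)=\delta$ and $\|\nabla\nu\|_2^2\le16\pi k$. Apply Proposition 5.1 with $\Lambda^2=16\pi k$ and $\eta=1-\delta/4\pi$, and put $R=S^{-1}$. This gives (1.4).

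Let $\phi=Y_z=\frac12e^u(e_1-ie_2)$. By (2.2),
$$a(\nu)\phi=\tfrac i4e^{2u}H=i\phi_{\bar z}.$$
Away from the ends and branch points, Lemma 2.1(b) then gives
$$0=D\bullet\phi=i\big(\phi_{\bar z}+S^{-1}S_{\bar z}\phi-\lambda_{\bar z}\phi\big)=ie^\lambda S^{-1}\big(e^{-\lambda}S\phi\big)_{\bar z}.$$
By Weyl's lemma, $\Phi=e^{-\lambda}S\,\partial Y$ is holomorphic off a finite set. Also $\Phi\cdot\Phi=0$, since $Y$ is conformal.

Because $\lambda$ is bounded, $|\Phi|\asymp|df|/|f-x_0|^2$. By (1.1), $\Phi$ is meromorphic on $S^2$ with the stated orders.

For the converse, take any representation (1.3) and let $S=R^{-1}$. Then $\nu^S$ is the Gauss map of a minimal surface, so $a(\nu^S)=0$. By (2.3), $|a(\nu)|^2\le\frac12|\nabla R|^2$. Integrating gives $2\delta\le\|\nabla R\|_2^2$. ∎

**Proof of Corollary D.** For $n=3$ we have $\mathfrak g=(\mathbb R^3,\times)$, $Q=S^2$ and $|\cdot|_*=|\cdot|$, and $\operatorname{Ad}$ is the usual action of $SO(3)$. Moreover $\int\omega(v)=-4\pi\deg v$.

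After reflecting the domain we may assume $d\le0$. Then (2.1) gives $\delta_v=2\mathcal E(v)$. Let $S$ be given by Proposition 5.1 and put $v_0=Sv$, so that $a(v_0)=0$. By (2.1) and (2.4), $v_0$ has degree $d$ and zero defect, so it is rational. Take $R=S^{-1}$. ∎

## 6. Proofs of Theorems B and C

By Poincaré's inequality and Fubini's theorem, every $R\in W^{1,2}(S^2,SO(n))$ has a value $R_0\in SO(n)$ with
$$\|R-R_0\|_{L^2(S^2)}\le C\|\nabla R\|_2 .\tag{6.1}$$

### Inverting back

Let $\Sigma$ be $\mathbb C$ or $\mathbb C\setminus\{0\}$. On each end use cylindrical coordinates $z=e^{\pm(t+i\vartheta)}$ with $t\ge0$. Let $\Sigma_0$ be the compact set obtained by removing $\{t>2\}$ from each end.

Call a smooth conformal immersion $X:\Sigma\to\mathbb R^n\setminus\{0\}$ *admissible* if:

- $|X|\asymp|\nabla X|\asymp1$ on $\Sigma_0$;
- $|X|\asymp|\nabla_{t,\vartheta}X|\asymp e^{\kappa t}$ on each end, for some $\kappa\in\{1,2,3\}$;
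- $f_0=\mathcal I\circ X\in W^{2,4}(S^2)$.

In the next lemma, constants depend only on the bounds in these three conditions.

**Lemma 6.1.** *Let $X$ be admissible. Suppose $dY=e^\lambda R\,dX$, $Y(1)=X(1)$ and $[\![R,\lambda]\!]\le\varepsilon$, with $\varepsilon$ sufficiently small. Then $Y$ omits $0$, and $g=\mathcal I\circ Y$ satisfies $dg=e^{\lambda'}R'\,df_0$ with*
$$\|g-f_0\|_{W^{2,2}(S^2)}+[\![R',\lambda']\!]\le C\varepsilon .$$

*Proof.* Put $M=e^\lambda R$. We measure $M$ and its derivatives in the operator norm. The Sobolev and Morrey inequalities give $|Y-X|\le C\varepsilon$ on $\Sigma_0$.

On an end, let $Z_j=\{j\le t\le j+2\}$. Let $M_j$ be the mean of $M$ on $Z_j$, and put $\varepsilon_j=\|\nabla M\|_{L^2(Z_j)}$. Then $\sum\varepsilon_j^2\le C\varepsilon^2$ and
$$\|M-M_j\|_{L^4(Z_j)}\le C\varepsilon_j,\qquad\|M_{j+1}-M_j\|\le C(\varepsilon_j+\varepsilon_{j+1}).$$
Since $d(Y-M_jX)=(M-M_j)dX$, Morrey's inequality bounds the oscillation of $Y-M_jX$ on $Z_j$ by $C\varepsilon_je^{\kappa j}$. Thus $s_j=e^{-\kappa j}\sup_{Z_j}|Y-M_jX|$ satisfies
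$$s_0\le C\varepsilon,\qquad s_{j+1}\le e^{-1}s_j+C(\varepsilon_j+\varepsilon_{j+1}).$$
It follows that $\sum s_j^2\le C\varepsilon^2$. Each $M_j$ is within $C\varepsilon$ of a rotation. With $w=|Y-MX|/|X|$, we conclude that
$$\Big\|\log\frac{|Y|}{|X|}\Big\|_\infty+\Big\|w\frac{|\nabla X|}{|X|}\Big\|_{L^2}+\|w\|_{L^2(S^2)}\le C\varepsilon .\tag{6.2}$$

Let $\hat y=Y/|Y|$ and $\hat x=RX/|X|$. For a unit vector $e$, let $P_e=I-2e\otimes e$. Since $d\mathcal I_x=|x|^{-2}P_{x/|x|}$, we have $dg=e^{\lambda'}R'df_0$ with
$$\lambda'=\lambda-2\log\frac{|Y|}{|X|},\qquad R'=P_{\hat y}P_{\hat x}R .$$

Put $\gamma=R\,dX/|X|$ and $q=e^\lambda|X|/|Y|$. Then $|q-1|+|\hat y-\hat x|\le Cw$, and
$$d\hat y=q(\gamma-\langle\hat y,\gamma\rangle\hat y),\qquad d\hat x=\gamma-\langle\hat x,\gamma\rangle\hat x+dR\,\frac X{|X|},\qquad d\log\frac{|Y|}{|X|}=\langle q\hat y-\hat x,\gamma\rangle .$$
Writing $P_{\hat y}P_{\hat x}-I=(P_{\hat y}-P_{\hat x})P_{\hat x}$, we obtain $|P_{\hat y}P_{\hat x}-I|\le Cw$ and
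$$|\nabla(P_{\hat y}P_{\hat x})|+\Big|\nabla\log\frac{|Y|}{|X|}\Big|\le Cw\frac{|\nabla X|}{|X|}+C|\nabla R| .$$
Together with (6.2), this gives $[\![R',\lambda']\!]\le C\varepsilon$.

Finally, let $M'=e^{\lambda'}R'$. We have $d(g-f_0)=(M'-I)df_0$ and $g(1)=f_0(1)$. Hence
$$\|g-f_0\|_{W^{2,2}}\le C\|M'-I\|_{W^{1,2}}\|\nabla f_0\|_\infty+C\|M'-I\|_{L^4}\|\nabla^2f_0\|_{L^4}\le C\varepsilon .\qquad∎$$

### Proof of Theorem B

Since $W(f)<8\pi$, every point of $f(S^2)$ has multiplicity one. Let $\varepsilon=C\eta^{-24}\sqrt\delta$ be the resulting bound in (1.4).

*Step 1: a bound for the conformal factor.* Let $e^{2u}g_{S^2}$ be the metric of $f$. By (1.1), $u$ is continuous. Apply Theorem A with $x_0=f(p)$. The form $\Phi$ has a double pole at $p$ and no zeros. Its length at $q\in S^2\subset\mathbb R^3$ is therefore a constant multiple of $|q-p|^{-2}$. So for some number $c(p)$,
$$\Big|u(q)-2\log\frac{|f(q)-f(p)|}{|q-p|}+c(p)\Big|\le\varepsilon\qquad(q\ne p).$$
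For almost every $p$, the Lipschitz map $f$ is differentiable at $p$ with stretch $e^{u(p)}$. Letting $q\to p$ gives $|c(p)-u(p)|\le\varepsilon$. By continuity,
$$\Big|2\log\frac{|f(q)-f(p)|}{|q-p|}-u(p)-u(q)\Big|\le2\varepsilon\qquad\text{for all }p\ne q.\tag{6.3}$$
This holds for every conformal reparametrisation of $f$.

Let $d=\operatorname{diam}f(S^2)$. Choose $p_1,p_2$ whose images realise the diameter, and $p_3$ with $f(p_3)$ equidistant from $f(p_1)$ and $f(p_2)$. The three images have mutual distances in $[d/2,d]$. Reparametrise so that the $p_i$ are equally spaced on a great circle. Then (6.3) gives $|u(p_i)-\log d|\le C+3\varepsilon$.

For any $q$ there is an $i$ with $|q-p_i|\ge\frac12$ and $|f(q)-f(p_i)|\ge d/4$, because each condition fails for at most one $i$. So $|u-\log d|\le C+5\varepsilon$ everywhere. The area normalisation forces $u$ to vanish somewhere, and thus
$$\|u\|_\infty\le C+10\varepsilon .\tag{6.4}$$

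*Step 2: large deficit.* Let $\varepsilon_0$ be a small absolute constant. If $\varepsilon\ge\varepsilon_0$, then $\sqrt\delta\ge c(\eta)$. Let $\bar f$ be the mean of $f$. The equation $\Delta f=e^{2u}H$ and (6.4) give $\|f-\bar f\|_{W^{2,2}}\le C(\eta)$. So any $\iota$ with $\iota(0)=\bar f$ works.

*Step 3: small deficit.* If $\varepsilon<\varepsilon_0$, then (6.3) and (6.4) show that $f$ is bi-Lipschitz with an absolute constant. Translate so that $f(\infty)=0$, and let $Y=\mathcal I\circ f$. Then $|Y|\asymp1+|z|$ and $|\nabla Y|\asymp1$.

Theorem A gives $dY=e^\lambda R\,dX$ with $X$ affine and conformal. By (6.1) we may rotate and translate $X$ so that $[\![R,\lambda]\!]\le C\varepsilon$ and $X(1)=Y(1)$.

Since $|X(1)|\le C$ and $|\nabla X|\asymp1$, we have $|X|\asymp|z|$ outside a disc of absolute radius. On that disc, Morrey's inequality gives $|X-Y|\le C\varepsilon$. Hence $|X|\asymp1+|z|$ everywhere.

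So $f_0=\mathcal I\circ X$ is a Möbius parametrisation of a round sphere, with bounded logarithmic conformal factor $u_0$. In particular $X$ is admissible with absolute constants. Lemma 6.1 gives
$$\|f-f_0\|_{W^{2,2}}+\|u-u_0\|_\infty\le C\varepsilon .$$
Comparing areas shows that the round sphere has radius $1+O(\varepsilon)$. Choose $\varphi$ so that $f_0\circ\varphi$ is a similarity. Since $u_0$ is bounded, $\varphi$ lies in a fixed compact set of automorphisms. Composing with $\varphi$ and rescaling the round sphere about its centre to radius $1$ completes the proof. ∎

### Proof of Theorem C

Let $\mathsf q(p_1,p_2)=(p_1^2-p_2^2,\ i(p_1^2+p_2^2),\ 2p_1p_2)$. The catenoid, Enneper's surface and Chen's graph are $X=2\operatorname{Re}\int\Phi_0$ with, respectively,
$$\Phi_0=\mathsf q(1,z)\frac{dz}{z^2},\qquad\Phi_0=\mathsf q(1,z)\,dz,\qquad\Phi_0=(1,i,z,iz)\,dz .$$
Fix the constants of integration, in $\mathbb R^3$ or $\mathbb R^4$, so that $X$ omits $0$. Put $f_0=\mathcal I\circ X$.

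In a local coordinate $\zeta$ at an end, $\nabla^2f_0=O(|\log|\zeta||)$ for the catenoid, and $\nabla^2f_0=O(1)$ in the other two cases. So all three models are admissible.

We use the classical spinor representation. A nowhere vanishing polynomial $P:\mathbb C\to\mathbb C^3$ of degree two with $P\cdot P=0$ equals $\mathsf q(v_0+v_1z)$ for linearly independent $v_0,v_1\in\mathbb C^2$. Indeed, $P_1\pm iP_2$ are coprime with product $-P_3^2$, so both are squares. Under $\mathsf q$, the group $SU(2)$ acts by rotations.

By Gauss–Bonnet, $W(f)=4\pi k+\delta$ with $k=2,3,2$ in the three cases. Since $\delta<4\pi$, the double point, or the image of the branch point, has multiplicity exactly $k$. Apply Theorem A at that point and put $\varepsilon=C\sqrt\delta$. We claim that, after a similarity of $Y$ and a reparametrisation, we may take $\Phi=\Phi_0$ with the bound $C\varepsilon$ in (1.4).

*Case 3.* Put the end at $\infty$. Then $\Phi=(c_0+c_1z)\,dz$, where $c_0,c_1$ are independent and $c_i\cdot c_j=0$ for all $i,j$. An affine change of $z$ makes $c_0,c_1$ Hermitian orthogonal and of equal length. Their real and imaginary parts are then four orthogonal vectors of equal length. So $\Phi$ is similar to $\Phi_0$.

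*Case 2.* Here $\Phi=\mathsf q(v_0+v_1z)\,dz$. An affine change of $z$ makes $v_0,v_1$ orthogonal and of equal length. The substitution $z\mapsto e^{i\vartheta}z$ multiplies $\det(v_0,v_1)$ by $e^{2i\vartheta}$, so we may take this determinant positive. Then $(v_0,v_1)\in\mathbb R_+SU(2)$, and $\Phi$ is similar to $\Phi_0$.

*Case 1.* Put the ends at $0$ and $\infty$, so that $\Phi=\mathsf q(v_0+v_1z)\,z^{-2}dz$. After scaling $z$, and scaling and rotating $Y$, we have $v_0=(1,0)$ and $v_1=(\alpha,\beta)$ with $|\alpha|^2+|\beta|^2=1$. Thus
$$\Phi=(c_{-1}z^{-1}+c_0+c_1z)\frac{dz}z,\qquad|c_{\pm1}|\le C,\qquad c_0=2(\alpha,i\alpha,\beta).$$
Since $Y$ is single-valued, on almost every circle $|z|=r$ we have
$$0=\int_0^{2\pi}\partial_\vartheta Y\,d\vartheta=-2\int_0^{2\pi}e^\lambda R\,\operatorname{Im}(c_{-1}z^{-1}+c_0+c_1z)\,d\vartheta .$$
Integrating over $1<r<2$ and using (6.1) gives $|\operatorname{Im}c_0|\le C\varepsilon$. Hence $(\alpha,\beta)$ is within $C\varepsilon$ of $(0,\pm1)$. Reflecting $Y$ and $\Phi$ in the third coordinate if necessary, we may take the plus sign.

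The group $\mathbb R_+\times SO(3)$ acts simply transitively on the nonzero null vectors of $\mathbb C^3$. So $\Phi=e^{\lambda_1}R_1\Phi_0$. For $(\alpha,\beta)$ near $(0,1)$, the pair $(R_1,\lambda_1)$ depends smoothly on $(\alpha,\beta)$ and on $z\in S^2$. It is therefore within $C\varepsilon$ of $(I,0)$ in $C^1(S^2)$. Absorbing it into $(R,\lambda)$ proves the claim.

In all three cases we now have $dY=e^\lambda R\,dX$. Using (6.1), rotate and translate $Y$ so that $[\![R,\lambda]\!]\le C\varepsilon$ and $Y(1)=X(1)$. Then $g=\mathcal I\circ Y$ has the form $\sigma\circ f\circ\varphi$, and Lemma 6.1 completes the proof. ∎

## 7. Sharpness

**The rate.** In Theorem A, the converse inequality shows that $\sqrt\delta$ is the correct order for every $f$.

For Theorem C, take a regular point $z_0$ of $f_0$ that is not an end of $X$. Let $N$ be a unit normal there, and let $0\ne\chi\in C_c^\infty(B_1)$. Consider
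$$f_0+tr\,\chi\big((z-z_0)/r\big)N,$$
reparametrised conformally. For fixed small $t$ and $r\to0$, its deficit tends to the Willmore energy of a compactly supported graph over a plane, which is comparable to $t^2$. The Möbius invariant measure $|A^\circ|^2d\mu$ gives mass $2\delta+o(1)$ to $B_r(z_0)$, and larger mass to the complement of $B_{\sqrt r}(z_0)$.

These two sets are separated by an annulus whose modulus tends to infinity. So in any conformal parametrisation one of them has spherical diameter $o(1)$, and $\int|A_{f_0}|^2d\mu_{f_0}=o(1)$ on that set. By (1.5), applied to $g$ and $f_0$, every normalisation has $\|\nabla R\|_2\ge\sqrt\delta-o(1)$.

**The threshold.** No bound on $\|\lambda\|_\infty$ holds at $\delta=4\pi$. Let $X$ be the catenoid, $f=\mathcal I\circ X$ and $x_0=\mathcal I(q)$, where $q$ lies on the catenoid. Then $k=1$, $\delta=4\pi$, and $Y$ is similar to $\mathcal I(X-q)$.

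As $|q|\to\infty$, the image of the waist under $\mathcal I(X-q)$ has length $O(|q|^{-2})$. It bounds a disc, the image of the half of the catenoid not containing $q$, whose area is at least $c|q|^{-2}$. By the isoperimetric inequality, these metrics are not uniformly bi-Lipschitz to the plane.

The bound $8\pi$ in Theorem B cannot be raised either, as two spheres joined by a catenoidal neck show [LS1].

**The periods.** Let $\chi\in C_c^\infty(B_{1/2}(1))$ equal $1$ near $z=1$, and consider
$$Y_t=\big(z+z^{-1},\ t\chi(z)(z-1)\big)\in\mathbb C^2 .$$
This surface has two simple ends and exactly one branch point, of order one. Also $W(Y_t)=O(t^2)$.

After uniformisation, any $\Phi$ as in Theorem A equals $(z-z_0)(c_0+c_1z)z^{-2}dz$, with $c_0,c_1$ independent and $c_i\cdot c_j=0$. Its residue $c_0-z_0c_1$ is a nonzero null vector, so it is not real. Hence $\operatorname{Re}\int\Phi$ has a nonzero period, however small $\delta$ is.

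**The weighted norm at a branch point.** The norm in [LN] has weight $e^{-2u}\asymp|z|^{-2m}$. Suppose $m\ge1$ and $v=g-f_0$ has finite weighted norm. Hardy's inequality gives $\int_{B_1}|z|^{-2m-2}|\nabla v|^2<\infty$. So $r^{-m}\nabla v(r\,\cdot)\to0$ in $L^2(B_1)$, and $g$ has the same unique blow-up as $f_0$ at the branch point.

Now let $X$ be Enneper's surface or Chen's graph. Let $U\in\mathfrak g$ generate rotations that move its limiting tangent plane $\Pi$, and put
$$Y_t=\exp\big(t\log\log(e+|z|^2)\,U\big)X .$$
For small $t$ this is an immersion, quasiconformal to $\mathbb C$. On $\{2^j\le|z|\le2^{j+1}\}$, after rescaling and a rotation, it differs from $X$ by $O(t/j)$ in $C^2$.

Since $\sum j^{-2}<\infty$, the conformal reparametrisation of $\mathcal I\circ Y_t$ satisfies hypothesis 2 or 3 of Theorem C with $\delta=O(t^2)$. Every plane $e^{sU}\Pi$ occurs as a blow-up at its branch point, and this non-uniqueness is Möbius invariant. So its weighted distance to the model is infinite in every normalisation.

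The exponents $15$ and $24$ in (1.4) have not been optimised.
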